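# Smooth structures on odd four-manifolds with cyclic fundamental group of even order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed oriented topological four-manifold with odd intersection form and cyclic fundamental group of even order has either no smooth structure or infinitely many. There is no restriction on the Betti numbers.

## 1. Introduction

**Theorem 1.** *Let $n\ge 2$ be even. Let $X$ be a closed oriented topological four-manifold with $\pi_1(X)=\mathbb Z/n$ and odd intersection form. Then $X$ admits either no smooth structure or infinitely many pairwise non-diffeomorphic smooth structures.*

**Previous results.**

- Baykur, Stipsicz and Szabó [BSS] proved this for $n\equiv 2 \pmod 4$, except when $b^+=b^-\le 7$. They built on the definite examples with $n=2$ in [LLP, SS].
- Ladu and Tagliente [LT] proved it for $4\mid n$ when $\min(b^+,b^-)\ge 15$.
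- Many cases with $b^+$ odd follow from symplectic geography [AP, To].
- Baykur [B] recently found infinitely many smooth structures on $\#_m(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$ for all odd $m\ge3$. He also gives extensions to signature zero manifolds with finite cyclic fundamental group, including exotic examples with $\pi_1=\mathbb Z/2$ and $b^+=b^-=1$. This covers part of the range left open by [BSS, LT].

**What is new.** Theorem 1 removes the congruence condition and all seven exceptions of [BSS], as well as the bound of [LT].

For $4\mid n$ it gives exotic *definite* manifolds of every positive rank, including infinitely many homeomorphic fake projective planes with fundamental group $\mathbb Z/n$. These cannot be obtained by blowing up the examples of [LT] or [B], and to my knowledge none were known. I also know of no earlier examples with $b^+=b^-=2$, or with $b^+=b^-=1$ and $4\mid n$. Odd $n$ and even forms are not treated here.

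**Method.** We construct manifolds containing a torus whose complement has fundamental group $\mathbb Z$. Surgeries on this torus produce every $\mathbb Z/n$ with $n$ even, and we distinguish the results by the Seiberg–Witten invariants of their double covers. The main construction is a symplectic manifold with $\pi_1=\mathbb Z/2$, odd form and $b^+=b^-=1$.

Several ideas come from earlier work. Quotients by free involutions are used in [LLP, SS, BSS], the braided torus of Section 4 is from [AP], and varying a torus surgery is the method of [FPS]. The monodromy in Section 5 is a form of the lantern relation (compare [BKM]). Gluing to the complement of a positive curve in order to create relations is also the mechanism of [B], and our last gluing resembles Symington's 3-fold sum [Sy]. The proof uses only the standard results in Section 2.

## 2. Tools

Manifolds are smooth and oriented. We write $[g,h]=ghg^{-1}h^{-1}$, and a *handle* is a one-holed torus. The meridian of a surface $L$ is $\mu_L$, and $\nu L$ is a tubular neighbourhood. To *fill* a boundary 3-torus along a primitive class $\gamma$ is to attach $T^2\times D^2$ with $\partial D^2\mapsto\gamma$. Torus surgery preserves the Euler characteristic $\chi$ and the signature $\sigma$.

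**(T1) Classification.** Closed smooth four-manifolds with $\pi_1=\mathbb Z/n$ and odd form are determined up to homeomorphism by $(b^+,b^-)$. This is [HK, Theorem C] combined with Donaldson's theorem [D].

**(T2) A numerical invariant.** Let $N$ be closed with $b_1=0$.

- If $b^+>1$, put $\|N\|=\sum_{\mathfrak s}|SW_N(\mathfrak s)|$.
- If $b^+=1$, let $\|N\|$ be the maximum of $|SW_N(\mathfrak s)|$ over all $\mathfrak s$ and both chambers. This is finite, because wall crossing changes an invariant by at most one [KM].

In both cases $\|N\|$ is an oriented diffeomorphism invariant.

**(T3) Taubes [Ta1, Ta2].** Let $(N,\omega)$ be closed symplectic with $b^+>1$ and canonical spin$^c$ structure $\mathfrak s_\omega$. Then $SW(\mathfrak s_\omega)=\pm1$. Moreover $SW(\mathfrak s_\omega+e)=0$ for every nonzero $e\in H^2(N;\mathbb Z)$ with $e\cdot[\omega]=0$.

**(T4) Morgan–Mrowka–Szabó [MMS].** Let $M$ be compact with boundary $m$ three-tori, and let $\varpi\in H_2(M;\mathbb R)$ have positive square. Let $\mathfrak s$ be a spin$^c$ structure with $c_1(\mathfrak s)|_{\partial M}=0$.

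Fill $M$ along $\gamma_1,\dots,\gamma_m$, and let $S(\gamma_1,\dots,\gamma_m)$ be the sum of the Seiberg–Witten invariants of all extensions of $\mathfrak s$. If the filled manifold has $b^+=1$, use the chamber selected by $\varpi$. With homology orientations induced from $M$, the function $S$ is the restriction of a multilinear function. This is the formula of [MMS] applied to one boundary component at a time; see also [FPS] for its use when $b^+=1$.

**(T5) Symplectic gluing.** A symplectic collar of a boundary hypersurface is determined by the restriction of the form [Got]. Hence an orientation-reversing identification of boundaries that preserves the restricted forms produces a symplectic manifold.

We also use symplectic sums [G] and Luttinger surgery [ADK]. The latter says that if $L$ is a Lagrangian torus and $\lambda$ is the Lagrangian push-off of an essential simple curve, then refilling along $\lambda+\mu_L$ gives a symplectic manifold. For Moser's theorem, neighbourhood theorems and flux, see [MS].

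**(T6) Van Kampen.** Suppose $X$ is obtained from a connected $X'$ by identifying disjoint connected pieces $Y_0,Y_1\subset\partial X'$ through $\Phi$. Then $\pi_1(X)$ is obtained from $\pi_1(X')$ by adding a generator $t$ and the relations
$$tgt^{-1}=\Phi(g),\qquad g\in\pi_1(Y_0).$$
If $K\subset Y_0$ is closed and nonseparating, the same holds for $X\setminus K$ with $g\in\pi_1(Y_0\setminus K)$. If $K$ is a torus and a loop $g\subset Y_0$ crosses it once, then $g^{-1}t^{-1}\Phi(g)t$ is a meridian of $K$, based along the final segment of $g$.

**(T7) Spin structures.** For a framed circle in a spin manifold, put $\epsilon=1$ if its induced spin structure bounds, and $\epsilon=0$ otherwise.

- On linear circles in a framed 2-torus or 3-torus, $\epsilon$ is given by a homomorphism $H_1\to\mathbb Z/2$.
- On the three boundary circles of a framed pair of pants, the values sum to $1$.
- A spin structure extends over a filling along $\gamma$ exactly when $\epsilon(\gamma)=1$.

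A non-spin four-manifold with torsion-free $H_1$ contains a closed oriented surface of odd square, by universal coefficients.

**(T8) Dehn–Nielsen [ZVC].** Automorphisms of closed surface groups are induced by diffeomorphisms. For a surface with one boundary component, mapping classes relative to the boundary correspond bijectively to automorphisms fixing the boundary loop.

## 3. A criterion, and folding

Let $T,L$ be disjoint tori with trivial normal bundles in a closed four-manifold $X$. Let $\lambda\subset\partial\nu L$ be a push-off of an essential simple curve of $L$. Write $X_p$ for the result of refilling $L$ along $\lambda+p\mu_L$.

Call these data **admissible** if the following hold.

**(a)** There is a homomorphism $\tau:\pi_1(X\setminus T)\to\mathbb Z$ with $\tau(\mu_T)=2$ that vanishes on $\pi_1(L)$.

**(b)** The double cover $\widetilde X$ defined by $\tau \bmod 2$ is symplectic with $b^+>1$, and the preimages of $T$ and $L$ are Lagrangian.

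**(c)** For infinitely many $p$, the induced map $\tau:\pi_1(X_p\setminus T)\to\mathbb Z$ is an isomorphism, and either $\sigma(X)$ is odd or $X_p\setminus T$ is not spin.

Blowing up $X$ away from the tori preserves admissibility.

**Proposition 2.** *Suppose $X$ carries admissible data and $n\geq2$ is even. Then there are infinitely many pairwise non-diffeomorphic closed four-manifolds with fundamental group $\mathbb Z/n$, odd form, and the same $\chi$ and $\sigma$ as $X$.*

*Proof.* Let $\Gamma$ be the set of primitive $\gamma\in H_1(\partial\nu T)$ with $\tau(\gamma)=n$. For $p$ as in (c) and $\gamma\in\Gamma$, refill $T\subset X_p$ along $\gamma$ to get $X_{p,\gamma}$. This manifold has fundamental group $\mathbb Z/n$, and its form is odd by (c) and (T7). Let $N_{p,\gamma}$ be its unique connected double cover.

Let $M\subset\widetilde X$ be the exterior of the preimage of $T\cup L$. Since the tori are Lagrangian, the dual of $[\omega]$ comes from a class $\varpi\in H_2(M;\mathbb R)$ of positive square, and $c_1(\mathfrak s_\omega)$ vanishes on $\partial M$.

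Apply (T4) to $\mathfrak s_\omega|_M$. Fill along the lifts of a class $\gamma\in H_1(\partial\nu T)$ with $\tau(\gamma)$ even, and along the two lifts of a class $\delta\in H_1(\partial\nu L)$. The resulting sum $P(\gamma,\delta)$ is a polynomial, homogeneous in $\gamma$ and homogeneous quadratic in $\delta$. Extensions of $\mathfrak s_\omega|_M$ to $\widetilde X$ differ by classes of Lagrangian tori, so (T3) gives
$$P(\mu_T,\mu_L)=\pm1.$$

Choose a basis $\gamma_0,\gamma_1,\gamma_2$ of $H_1(\partial\nu T)$ with $\tau(\gamma_0)\in\{1,2\}$ and $\tau(\gamma_1)=\tau(\gamma_2)=0$. For all coprime $i,j$ we have
$$\frac{n}{\tau(\gamma_0)}\gamma_0+i\gamma_1+j\gamma_2\in\Gamma.$$
So $\Gamma$ is Zariski dense in an affine plane that misses the origin. A nonzero homogeneous polynomial cannot vanish on such a plane, so we can fix $\gamma\in\Gamma$ with $P(\gamma,\mu_L)\ne0$. Then
$$P(\gamma,\lambda+p\mu_L)=p^2P(\gamma,\mu_L)+O(p)$$
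is unbounded, and it is a sum of Seiberg–Witten invariants of $N_{p,\gamma}$.

If $b^+(N_{p,\gamma})>1$, it follows that $\|N_{p,\gamma}\|$ is unbounded. If $b^+=1$, the core tori have square zero and are orthogonal to $\varpi$, so they are torsion classes. The sum then has at most $|H_1(N_{p,\gamma})|=n/2$ terms, and again $\|N_{p,\gamma}\|$ is unbounded.

Thus the $X_{p,\gamma}$ have infinitely many oriented diffeomorphism types, and hence infinitely many unoriented ones. ∎

### Folding

Let $V$ be compact and connected, and let $\Theta$ be a free orientation-reversing involution of $\partial V$. The *fold* $X=V/\Theta$ is a closed oriented manifold with double cover $V\cup_\Theta V$.

Suppose that $\partial V=Y_0\cup Y_1$, where $\Theta$ exchanges the connected pieces $Y_0,Y_1$, and that their common boundary projects to a single torus $T$. Then $X\setminus T$ is obtained from $V$ by identifying the interiors of $Y_0$ and $Y_1$. Intersection with this hypersurface defines
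$$\tau:\pi_1(X\setminus T)\to\mathbb Z.$$
A meridian of $T$ crosses the hypersurface twice in the same direction, so $\tau(\mu_T)=2$ for a suitable orientation. The double cover defined by $\tau\bmod 2$ is $V\cup_\Theta V$.

**Folding along a genus two surface.** Let $\Sigma$ be a symplectic surface of genus two and square zero in a closed symplectic $(Y,\omega)$. Write $\Sigma=H_0\cup H_1$ as a union of handles. Up to isotopy, any orientation-reversing diffeomorphism $H_0\to H_1$ extends to a free involution $\rho$ of $\Sigma$ that rotates the common boundary by $\pi$. By Moser's theorem we may assume that $\rho$ reverses the area form.

Take $V=Y\setminus\nu\Sigma$, with $\Theta=\rho\times\mathrm{id}$ on $\Sigma\times S^1$ and $Y_i=H_i\times S^1$. Then
$$\chi(X)=\chi(Y)+2,\qquad \sigma(X)=\sigma(Y).$$
Locally $T$ is the product of $S^1$ with a knot in an orientable three-manifold, so its normal bundle is trivial. By (T5), the forms $\omega$ and $-\omega$ on the two copies of $V$ glue to a symplectic form on $\widetilde X$. For every simple closed curve $\gamma\subset\Sigma$, the torus $\gamma\times S^1$ is Lagrangian. This includes the preimage of $T$.

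## 4. The definite case

**Proposition 3.** *There are admissible data with $\chi=3$ and $\sigma=-1$.*

*Proof.* **Construction.** Let $Y$ be a symplectic torus bundle over a torus, with fibre loops $x,y$ and base loops $a,b$. The monodromy along $a$ is the identity. Along $b$ it is an area-preserving Dehn twist $x\mapsto xy$, $y\mapsto y$, supported away from the origin. Then $\chi(Y)=\sigma(Y)=0$ and $b_1(Y)=3$.

Let $S$ be the section through the origin. Over a small disc $D\subset\mathbb C$ in the base, consider the symplectic torus
$$B=\{(\xi,\eta,\zeta)\in(\mathbb R/\mathbb Z)^2\times D:\ \zeta^2=\varepsilon^2e^{2\pi i\eta}\},$$
where $\xi,\eta$ are the coordinates along $x,y$. It meets $S$ positively at $\zeta=\pm\varepsilon$. Smooth the intersection at $+\varepsilon$ and blow up the other. This gives a symplectic surface $\Sigma\subset Y\#\overline{\mathbb{CP}}{}^2$ of genus two and square zero.

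Let $L$ be the Lagrangian product of a fibre curve parallel to $x$, missing the origin, with a base curve parallel to $a$, missing $D$. Let $\lambda$ be the product push-off of the first factor. By (T6), the group $\pi_1(Y_p)$ is generated by $x,y,a,b$, and
$$a\text{ is central},\qquad [x,y]=1,\qquad bxb^{-1}=xy,\qquad x\,(y^{-1}b^{-1}yb)^p=1. \tag{1}$$

**The meridian of $\Sigma$ is central.** Consider $Y_p\setminus(S\cup B)$, with base point near $S$ over $\partial D$. By (T6), the fundamental group of the part outside $D$ is generated by $x,y,a,b$, and $bxb^{-1}=xy$ holds there.

The part over $D$ is a bundle over the punctured fibre torus, with fibre a twice-punctured disc. It adds two meridians $m_\pm$ of $B$. Their product is $\partial D$, so one of them suffices.

The meridian $m=[x,y]$ of $S$ commutes with $a$ and $b$. Also $m_+$ commutes with $x$, because $B$ is invariant under translation in $\xi$. Smoothing and blowing up only add relations, and smoothing gives $m_+=m^{\pm1}$. So the fundamental group of the complement of $\Sigma$ is generated by $x,a,b$, and $m$ is central in it.

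**The fold.** The group $\pi_1(\Sigma)$ has generators $a,b,x,y'$ with relation $[a,b][x,y']=1$. They map to $a,b,x,y^{\pm2}$ in $\pi_1(Y_p)$. Put
$$A_1=x^{-1}ba,\qquad B_1=b,\qquad A_2=x,\qquad B_2=x^{-1}by'.$$
These elements form another basis of the free group on $a,b,x,y'$, and
$$[A_1,B_1][A_2,B_2]=(x^{-1}b)\,[a,b][x,y']\,(x^{-1}b)^{-1}.$$
By (T8) they define a decomposition of $\Sigma$ into two handles. Fold along $\Sigma$ using $A_1\mapsto B_2$ and $B_1\mapsto A_2$, and call the result $X$.

Then $\chi(X)=3$, $\sigma(X)=-1$, and (a) holds. Mayer–Vietoris gives $b_1(\widetilde X)\ge3+3-4=2$. Hence $b^+(\widetilde X)=1+b_1(\widetilde X)>1$, and (b) holds.

**The group.** Let $G=\pi_1(X_p\setminus T)$. The generator $t$ from (T6) commutes with $m$, so $m$ is central in $G$. In $G/\langle m\rangle$ we have (1), together with
$$tA_1t^{-1}=B_2,\qquad tbt^{-1}=x.$$
By (1), $x$ commutes with $B_2xB_2^{-1}=xy$. Conjugating by $t^{-1}$ shows that $b$ commutes with
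$$A_1bA_1^{-1}=x^{-1}bx=yb.$$
So $b$ commutes with $y$, and (1) gives $x=1$. It follows that $b=y=1$. Then $B_2=1$, so $a=A_1=1$.

Thus $G/\langle m\rangle$ is cyclic, so $G$ is abelian and $m=[x,y]=1$. Therefore $G=\langle t\rangle\cong\mathbb Z$, which proves (c). ∎

## 5. A symplectic manifold with $\chi=4$ and $\sigma=0$

Call $(W,T,L,\Sigma)$ a **block** if the following hold.

**(W1)** $W$ is closed symplectic with $\sigma(W)=0$. The surfaces $T,L,\Sigma$ are disjoint. Both $T$ and $L$ are Lagrangian tori, and $\Sigma$ is symplectic of genus two and square zero.

**(W2)** There is a homomorphism $\tau$ as in (a) that takes an odd value on $\pi_1(\Sigma)$.

**(W3)** For some Lagrangian push-off $\lambda$ on $\partial\nu L$ and every $p$, the map $\tau:\pi_1(W_p\setminus(T\cup\Sigma))\to\mathbb Z$ is an isomorphism, and $W_p\setminus T$ is not spin.

**Proposition 4.** *There is a block with $\chi=4$.*

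We glue a piece $E$, made from a surface bundle, to the complement $C$ of two curves in a ruled surface. We then fold the boundary. The loop names in this section are independent of Section 4.

### 5.1. Monodromy

Take a disc with four holes, a base point $*$ on its outer boundary, and standard loops $v,k,c,y$ around the holes. Glue hole $v$ to hole $c$, and hole $k$ to hole $y$. The result is a genus two surface $F$ with one boundary component. Its fundamental group is free on $c,d,y,e$, where $d,e$ run through the two tubes, and
$$v=dc^{-1}d^{-1},\qquad k=ey^{-1}e^{-1},\qquad z:=[\partial F]=vkcy.$$
Put
$$r=zy^{-1},\qquad w=zc^{-1},\qquad x=cyc^{-1},\qquad f=ec^{-1}.$$
Then
$$r=vkc=wx^{-1}c,\qquad w=vkx,\qquad k=fx^{-1}f^{-1}.$$

Let $P_y$ be the pair of pants with boundary loops $z,r,y$.

In the basis $c,d,x,f$ we have $z=v\cdot(fx^{-1}f^{-1}x)\cdot c$. So $F$ is also the union of three pieces:

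- a pair of pants $P_c$ with boundary loops $z,w,c$;
- a pair of pants $P'$ with boundary loops $w,v,v^{-1}w$;
- a handle $H$ with $\pi_1(H)=\langle x,f\rangle$ and boundary $v^{-1}w$.

Define two automorphisms:

| | $c$ | $d$ | $y$ | $e$ |
|---|---|---|---|---|
| $A$ | $rcr^{-1}$ | $rdr^{-1}$ | $y$ | $rey$ |
| $\phi$ | $k$ | $de^{-1}$ | $cy$ | $d$ |

The map $A$ is the product of opposite Dehn twists about the boundary curves $r,y$ of $P_y$. We have $\phi(v)=dyd^{-1}$ and $\phi(k)=d(cy)^{-1}d^{-1}$, so
$$\phi(vk)=v,\qquad \phi(r)=vk,\qquad\phi(z)=z.$$
By (T8), $\phi$ is a mapping class.

The conjugate $A'=\phi A\phi^{-1}$ fixes $vk$ and $cy$. Its inverse is
$$c\mapsto xcx^{-1},\quad y\mapsto x,\quad d\mapsto(vk)^{-1}d(cy)^{-1},\quad e\mapsto(vk)^{-1}e(cy)^{-1}.$$
In particular $A'^{-1}(r)=zx^{-1}$. Define $h(g)=z^{-1}\,A'^{-1}(A(g))\,z$. Substitution gives
$$h(c)=c,\qquad h(d)=w^{-1}dc^{-1},\qquad h(g)=w^{-1}gw\quad(g=v,x,f). \tag{2}$$
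Thus $h$ is the product of opposite Dehn twists about the boundary curves $w,c$ of $P_c$.

### 5.2. The piece $E$

Let $B$ be a handle with generators $a,b$ and boundary loop $a'^{-1}a$, where $a'=bab^{-1}$. Cut $B$ along a curve parallel to $a$. Over the resulting pair of pants take the $F$-bundle in which $a,a'$ act by $A,A'$. Let $M_A,M_{A'}$ be the mapping tori over the two cut circles. The map $\phi$ identifies them.

Let $Q$ be the component of the complement of the twisting annuli of $A$ that does not contain $\partial F$. Then $M_A$ contains $Q\times S^1$, whose circle factor is
$$u=r^{-1}a.$$
The group $H_1(Q,\partial Q)$ has basis $c$, $d$ and the arc $e\cap Q$. Choose $\xi:Q\to S^1$, zero near $\partial Q$, with degrees $1,0,0$ on this basis. Let $\Xi$ be the diffeomorphism of $M_A$ that rotates the circle over $q\in Q$ by $\xi(q)$ and is the identity elsewhere. It sends $c$ to $cu$ and fixes $d,e,y,a$.

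Define $E$ by gluing $M_A$ to $M_{A'}$ through $\phi\circ\Xi$. Its boundary has a horizontal part $B\times\partial F$ and a vertical part over $\partial B$. Also $\chi(E)=\chi(F)\chi(B)=3$.

Let $L\subset Q\times S^1$ be the torus over the core of the tube joining holes $v$ and $c$, and take $\lambda=u$. The loops $a,c,y,e$ miss $L$, and $d$ crosses it once. Note that
$$\phi\Xi(c)=k(vk)^{-1}a'=v^{-1}a'.$$
By (T6), $\pi_1(E_p)$ is generated by $a,b,c,d,e,y$, and
$$aga^{-1}=A(g)\quad(g\in\pi_1F),\qquad bcb^{-1}=v^{-1}a',\qquad byb^{-1}=cy,\qquad beb^{-1}=d, \tag{3}$$
$$r^{-1}a\,\mu_L^{\,p}=1,\qquad \mu_L=d^{-1}b^{-1}(de^{-1})b. \tag{4}$$
The element
$$s=z^{-1}a'^{-1}a$$
acts on $\pi_1(F)$ by $h$.

### 5.3. The piece $C$

Let $\mathcal E$ be an elliptic curve and $\eta\in\mathcal E$ a point of order two. In the ruled surface $\operatorname{Sym}^2\mathcal E$ consider the smooth elliptic curves
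$$D_1=\{\{0,q\}:q\in\mathcal E\},\qquad D_2=\{\{q,q+\eta\}:q\in\mathcal E\}.$$
Pulling back to $\mathcal E\times\mathcal E$ gives
$$D_1^2=1,\qquad D_2^2=0,\qquad D_1\cdot D_2=1.$$
For the ruling $\operatorname{Sym}^2\mathcal E\to\mathcal E$ given by addition, $D_1$ is a section and $D_2$ is an unramified double cover.

Let $C$ be the exterior of $D_1\cup D_2$, so that $\chi(C)=1$. Its boundary consists of two *faces*, which are circle bundles over handles $D_1^\circ,D_2^\circ$. They meet in a torus spanned by the meridians $m_1,m_2$.

**Lemma 5.** *The first face generates $\pi_1(C)$. The abelian subgroup $\Lambda=\langle m_1,m_2\rangle$ is normal, with quotient $\pi_1(\mathcal E)$. A loop commutes with $m_2$ if the cover $D_2\to\mathcal E$ is trivial along its projection. Otherwise it conjugates $m_2$ to $(m_1m_2)^{-1}$.*

*Proof.* Deleting the ruling fibre through $D_1\cap D_2$ leaves a bundle of thrice-punctured spheres, whose fundamental group surjects onto $\pi_1(C)$. A push-off of $D_1$ is a section of this bundle.

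In a fibre close to the deleted one, two punctures lie near the double point. Loops around them generate the fibre group and represent the commuting elements $m_1,m_2$. So the image of the fibre group is $\Lambda$, and the third puncture has meridian $(m_1m_2)^{-1}$.

The first face contains both $\Lambda$ and the section. Killing $\Lambda$ gives $\pi_1(\operatorname{Sym}^2\mathcal E)=\pi_1(\mathcal E)$. Finally, monodromy permutes the two punctures on $D_2$ according to the double cover. ∎

### 5.4. The manifold $W$

Identify $B$ with $D_1^\circ$ so that the double cover is trivial along $b$ and nontrivial along $a$.

Since $D_1^2=1$, a section of the first face has boundary $m_2^{\pm1}m_1^{\pm1}$. Identify that face with $B\times\partial F$, sending the section to $B\times\{*\}$. Since $a'^{-1}a=zs$, we can choose the direction of the circle factor so that
$$z=m_1^{\pm1},\qquad s=m_2^{\pm1}.$$
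Orient $E$ compatibly and set $V=E\cup C$. Then $\chi(V)=4$.

By Lemma 5, $\pi_1(V_p)$ is generated by $a,b,c,d,e,y$. The subgroup $\Lambda=\langle z,s\rangle$ is abelian, $a'\in a\Lambda$, and
$$[b,s]=1,\qquad asa^{-1}=a'sa'^{-1}=s^{-1}z^{\pm1}. \tag{5}$$

Since $D_2^2=0$, the second face is $D_2^\circ\times S^1$, with $\partial D_2^\circ=z^{\pm1}$ and circle factor $s^{\pm1}$. Thus $\partial V$ is the mapping torus of $h$, extended by the identity, on the genus three surface
$$F'=F\cup D_2^\circ=I\cup O,\qquad I=P_c\cup D_2^\circ,\qquad O=P'\cup H.$$
Both $I$ and $O$ are two-holed tori. They meet along the two twisting curves of $h$.

Choose an orientation-preserving involution $\theta$ of $F'$ with these properties.

- It exchanges the two twisting annuli, and $\theta h\theta=h^{-1}$.
- It takes $P_c$ to $P'$ and $D_2^\circ$ to $H$.
- The loops $\theta^{-1}(x)$ and $\theta^{-1}(f)$ project to $b^{\pm1}$ and $a^{\pm2}$ in $\pi_1(\mathcal E)$.

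The first property is possible because the two twists are opposite. The last is possible because $b,a^2$ is a basis of the image of $\pi_1(D_2)$.

On the mapping torus put $\Theta(q,\vartheta)=(\theta q,-\vartheta)$. This involution reverses orientation. It exchanges the parts over $I$ and $O$, and also the two tori between them, so it is free. Define
$$W=V/\Theta.$$
Let $T$ be the common image of these two tori, with $\tau$ as in Section 3. Let $\Sigma$ be the image of the fibre $\vartheta=1/2$.

The surface $\Sigma$ has genus two and square zero, and its preimage in the double cover is connected. For now it meets $T$ in a circle.

### 5.5. The symplectic form

**Lemma 6.** *$W$ has a symplectic form for which $\Sigma$ is symplectic and $L$ is Lagrangian, with $\lambda$ a Lagrangian push-off. The torus $T$ and its parallel copies in a collar of $\partial V$ are Lagrangian.*

*Proof.* **Area-preserving monodromy.** Cap $F$ with a small disc $\Delta$ and give the closed surface $\widehat F$ an area form. Both $P_y\cup\Delta$ and $P_c\cup\Delta$ are annuli, which we take to be thin.

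On slightly larger annuli, use area coordinates $(\varphi,\ell)\in\mathbb R/\mathbb Z\times[0,\kappa+\delta]$, with the same small $\kappa>\delta>0$ for both. Represent $A$ and $h$ by maps
$$(\varphi,\ell)\longmapsto(\varphi\pm\beta(\ell),\ell).$$
Here $\beta$ rises from $0$ to $1$ on $[0,\delta]$, equals $1$ on $[\delta,\kappa]$, and satisfies $\beta(\kappa+\ell)=1-\beta(\ell)$ for $0\le\ell\le\delta$. Represent $\phi$ by an area-preserving map equal to the identity near $\Delta$.

On $\widehat F$, each of $A,A',h$ is symplectically isotopic to the identity. Its flux is $\kappa$ times the dual of the loop traced by $\Delta$, and this loop is determined by the induced inner automorphism of $\pi_1(\widehat F,*)$. Since $A'^{-1}A$ and $h$ induce the same automorphism, they have the same flux.

**The form on $E$.** On the flat bundle over the pair of pants, take the sum of the fibre form and an area form pulled back from $B$. On $Q\times S^1$ this restricts to a form pulled back from $Q$, which $\Xi$ preserves. By (T5), $E$ is symplectic. The torus $L$ and its parallels in $Q\times S^1$ are Lagrangian, so $\lambda$ is a Lagrangian push-off.

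**Attaching $C$.** Take a Kähler form on $\operatorname{Sym}^2\mathcal E$. Make $D_1,D_2$ symplectically orthogonal by a small isotopy [G, Lemma 2.3], and remove standard disc bundles. On each face the form is then pulled back from $D_i^\circ$. Near the corner, $C$ is $T^2\times\{J_1,J_2\ge0\}$ in action-angle coordinates.

Give $B$ the area form of $D_1^\circ$, and choose the sign of the fibre form to match the orientation of $E$. The forms on $E$ and $C$ then glue by (T5). Near the corner the gluing is linear, and the union is $T^2$ times the region above the graph of a piecewise linear function of $J_1$. Round this graph.

The fibres $F'$ of $\partial V$ are now symplectic. The return map of the characteristic flow is $A'^{-1}A$, extended by the identity and composed with a twist near $\partial F$. Since $P_c$ is thin, we can rescale the forms on $C$ and $B$ so that $I$ and $O$ have equal areas.

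By Section 5.4, the return map is isotopic to $h$ through maps supported in a neighbourhood of $F$. The flux of their difference can be computed in $\widehat F$, because $H^1(F,\partial F)\cong H^1(\widehat F)$. There the extra twist is supported in a disc and has zero flux. So the return map is Hamiltonian isotopic to $h$.

**Folding.** A collar of $\partial V$ has the form $\Omega+dJ\wedge d\vartheta$, where $\Omega$ is the two-form of the symplectic mapping torus. Extend it to a half-infinite collar. A Hamiltonian isotopy of the monodromy gives a symplectomorphism of these models that changes $J$ by a bounded amount. Cutting far out, we may therefore assume that $\partial V$ is exactly the symplectic mapping torus of $h$.

Take $\theta$ to exchange the twisting annuli by translation by $\pm\kappa$, so that $\theta h\theta=h^{-1}$. Since $I$ and $O$ have equal areas, Moser's theorem makes $\theta$ area-preserving everywhere. The free involution
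$$(q,\vartheta,J)\longmapsto(\theta q,-\vartheta,-J)$$
of the two-sided collar is then symplectic. So the form descends to $W$.

The surface $\Sigma$ is a quotient of a symplectic fibre. The torus $T$ and its parallels lie over an $h$-invariant circle at constant $J$, so they are Lagrangian. ∎

### 5.6. The fundamental group

**Lemma 7.** *For every $p$, the map $\tau:\pi_1(W_p\setminus(T\cup\Sigma))\to\mathbb Z$ is an isomorphism.*

*Proof.* This space is obtained from $V_p$ by identifying the interiors of $I\times(-\tfrac12,\tfrac12)$ and $O\times(-\tfrac12,\tfrac12)$. By (T6), its group is generated by $a,b,c,d,e,y$ and an element $t$ that acts on $\pi_1(I)$ as $\theta$. All computations below take place in this group. Our choice of $\theta$ gives
$$t\langle c,w\rangle t^{-1}=\langle v,w\rangle,\qquad tzt^{-1}=(v^{-1}w)^{\pm1}, \tag{6}$$
$$t^{-1}xt\in b^{\pm1}\Lambda,\qquad t^{-1}ft\in a^{\pm2}\Lambda. \tag{7}$$
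Within $\langle v,w\rangle$, the elements $tct^{-1}$ and $twt^{-1}$ are conjugate to $w^{\pm1}$ and $v^{\pm1}$ respectively. None of the signs will matter.

Put $s'=ws$. By (2), $s$ commutes with $c,z,w$, and $s'$ commutes with $v,x,f,w,s$. An element that commutes with two of $s,s',w$ commutes with the third.

*Step 1: $c$ commutes with $w$.* The element $s$ commutes with $b$ and $c$, and hence with $bcb^{-1}=v^{-1}a'$. By (5),
$$vsv^{-1}=a'sa'^{-1}=s^{-1}z^{\pm1}. \tag{8}$$
So $z\in\langle v,s\rangle$, and therefore $z$ commutes with $s'$. It also commutes with $s$, and hence with $w$. As $z=wc$, the claim follows.

*Step 2: $s$ commutes with $v$ and $a$.* By Step 1 and (6), the group $\langle v,w\rangle$ is abelian. Hence
$$tct^{-1}=w^{\pm1},\qquad twt^{-1}=v^{\pm1}. \tag{9}$$
Now $v$ commutes with $w$ and $s'$, so it commutes with $s$. By (8) and (5), $z=s^{\pm2}$ and $a$ commutes with $s$. Thus $\Lambda=\langle s\rangle$ commutes with $a,b,c,v,w$. In particular $v$ commutes with $c=w^{-1}z$.

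*Step 3: $a$ commutes with $c$.* By (3) and $r=wx^{-1}c$,
$$ava^{-1}=rvr^{-1}=w(x^{-1}vx)w^{-1}.$$
The left side commutes with $s$ and the right side with $s'$. So $x^{-1}vx$ commutes with $w$.

Conjugate this statement by $t^{-1}$. By (7) and (9), $b^{\mp1}wb^{\pm1}$ commutes with $c$. Since $w=zc^{-1}$ and $z$ commutes with $b$ and $c$, either sign gives
$$[c,bcb^{-1}]=1.$$
So $a'=v\cdot bcb^{-1}$ commutes with $c$, and so does $a\in a'\Lambda$.

*Step 4: $z=1$.* By Step 3, (7) and (9), $f$ commutes with $w$, and hence with $s$. Therefore $d=beb^{-1}=bfcb^{-1}$ commutes with $s$. By (2), this says $d=w^{-1}dc^{-1}$, that is, $w=v$. Now (6) gives $z=1$. Consequently
$$v=w=c^{-1},\qquad r=y^{-1}.$$

*Step 5: the remaining generators.* We have $c=aca^{-1}=y^{-1}cy$, so $x=y$ commutes with $w$. By (7) and (9), $b$ commutes with $c$. Thus
$$a'=v\cdot bcb^{-1}=1.$$
It follows that $a=s=1$ and $\Lambda=1$. By (7), $f=1$. Hence $e=c$ and $d=beb^{-1}=c$.

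Relation (4) now gives $\mu_L=c^{-1}$ and $y=c^p$. So $b$ commutes with $y$, and $byb^{-1}=cy$ forces $c=1$. Therefore $d=e=y=x=1$, and (7) gives $b=1$.

The group is thus generated by $t$, and $\tau(t)=\pm1$. ∎

### 5.7. Parity

**Lemma 8.** *$W_p\setminus T$ is not spin.*

*Proof.* Suppose it is spin. Frame curves in a fibre using the normal direction in the fibre and the two base directions.

Transport around $b$ carries $y$ to $\phi(y)=cy$, avoiding $L$ and the support of $\Xi$. So $\epsilon(y)=\epsilon(cy)$. The curves $c,y,cy$ bound a pair of pants, so (T7) gives $\epsilon(c)=1$.

In a hypersurface parallel to $\partial V$, the part over the twisting annulus of $c$ is $T^2\times[0,1]$. The circles $\{\mathrm{pt}\}\times S^1$ at its two ends, over $I$ and over $O$, differ by $\pm c$ in $H_1(T^2)$. With their product framings they are isotopic in $W_p\setminus T$, up to orientation, because $\Theta$ identifies $I\times S^1$ with $O\times S^1$. So (T7) gives $\epsilon(c)=0$, a contradiction. ∎

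*Proof of Proposition 4.* Push $T$ slightly into the interior of $V$. It remains Lagrangian and is now disjoint from $\Sigma$.

By Lemma 7, a meridian of $\Sigma$ is null-homotopic in the complement of $\Sigma$ and the original torus. The null-homotopy misses a sufficiently small push-off, so the conclusion of Lemma 7 persists. Together with Lemma 8, this gives (W3). Property (W2) holds because $L\subset\operatorname{int}V$ and $\Sigma$ has connected preimage in the double cover.

It remains to compute the signature. The manifold $W_1$ is obtained by Luttinger surgery, so it is symplectic. It has $\pi_1=\mathbb Z/2$ and $\chi=4$, and therefore $b_2=2$. It contains the symplectic surface $\Sigma$ of square zero, so its form is indefinite. Hence $\sigma(W)=\sigma(W_1)=0$. ∎

## 6. All signature zero cases

**Lemma 9.** *There is a block with $\chi=4j$ for every $j\ge1$.*

*Proof.* Given a block, we increase $\chi$ by four. Choose standard curves $\alpha_1,\beta_1,\alpha_2,\beta_2$ on $\Sigma$ with $\tau(\beta_1)=\tau(\beta_2)=0$. Form the symplectic sum with $\Sigma\times T^2$ along $\Sigma$, and take another copy $\Sigma\times\{\mathrm{pt}\}$ as the new surface.

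Let $\xi,\eta$ be standard circles in $T^2$ that miss the gluing disc and this point. Perform Luttinger surgery on $\alpha_1\times\xi$ along $\xi$, and on $\alpha_2\times\eta$ along $\eta$. The Euler characteristic increases by four and the signature is unchanged. Extend $\tau$ by zero on $\xi,\eta$. Then (W1) and (W2) hold.

For (W3), work in the complement of $T$ and the new surface, after refilling $L$. Before the two Luttinger surgeries, the group is obtained from the old group $\mathbb Z$ by adjoining generators $\xi,\eta$ that commute with the image of $\pi_1(\Sigma)$.

Each of the tori $\beta_1\times\eta$ and $\beta_2\times\xi$ meets one surgery torus once and misses the other. So each surgery meridian is a commutator with a conjugate of some $\beta_i$. The $\beta_i$ are null-homotopic in the old complement, so both meridians are trivial. The surgeries therefore kill exactly $\xi$ and $\eta$, leaving $\mathbb Z$.

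By (T7), the old $W_p\setminus T$ contains a closed oriented surface of odd square. Arrange that it meets $\nu\Sigma$ in normal discs over points $q\notin\alpha_1\cup\alpha_2$. Replace each disc by a punctured $\{q\}\times T^2$. This preserves its square, so the new complement is not spin. ∎

**Proposition 10.** *For every $i\ge1$ there are admissible data with $\chi=2i+2$ and $\sigma=0$.*

*Proof.* A closed manifold with $\sigma=0$ and $\chi\ge8$ has $b^+>1$. So every block is admissible, and Lemma 9 settles odd $i$.

For $i=2j$, take a block with $\chi=4j$ and let $Y=W_1$. Then $Y$ is symplectic and $\pi_1(Y\setminus\Sigma)=\mathbb Z/2$. The meridian of $\Sigma$ is trivial in this group, and $\pi_1(\Sigma)$ maps onto it.

Write $\Sigma=H_0\cup H_1$ so that $\pi_1(H_1)$ maps trivially. Choose a simple closed curve $\gamma\subset H_0$ that maps nontrivially. Fold along $\Sigma$ to get $X$, with $\chi(X)=4j+2$ and $\sigma(X)=0$. Let $T$ now denote the torus of this fold, and put $L=\gamma\times S^1$. Conditions (a) and (b) hold by Section 3.

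By (T6), $\pi_1(X\setminus(T\cup L))$ is generated by $\mathbb Z/2$ and $t$. A parallel copy of $\gamma$ lies in $H_0\setminus\gamma$, and $t$ conjugates it into the trivial image of $\pi_1(H_1)$. So the group is $\langle t\rangle\cong\mathbb Z$. As $\tau$ vanishes on $\partial\nu L$, every refilling of $L$ preserves this group.

If $X\setminus(T\cup L)$ is not spin, any $\lambda$ gives (c). Otherwise it has two spin structures, and they agree on $\partial\nu L$ because $\tau$ vanishes there. The homomorphism $\epsilon$ vanishes on some primitive class $\lambda$ in a push-off of $L$. For even $p$ we then have $\epsilon(\lambda+p\mu_L)=0$. By (T7), $X_p\setminus T$ is not spin, so (c) holds. ∎

## 7. Proof of Theorem 1

Suppose that $X$ is smoothable. After reversing orientation we may assume $b^+\le b^-$. Since the form is odd, $b^-\ge1$.

If $b^+=0$, take the data of Proposition 3 and blow up $b^--1$ times. If $b^+\ge1$, take the data of Proposition 10 with $i=b^+$ and blow up $b^--b^+$ times. In both cases we obtain admissible data with the Euler characteristic and signature of $X$.

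Proposition 2 gives infinitely many pairwise non-diffeomorphic smooth manifolds with these invariants, odd form and fundamental group $\mathbb Z/n$. By (T1), they are all homeomorphic to $X$. ∎

## References

[ADK] D. Auroux, S. K. Donaldson, L. Katzarkov, *Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves*, Math. Ann. 326 (2003).

[AP] A. Akhmedov, B. D. Park, *Exotic smooth structures on small 4-manifolds with odd signatures*, Invent. Math. 181 (2010).

[B] R. İ. Baykur, *Small exotic 4-manifolds with signature zero*, arXiv:2611.39081.

[BKM] R. İ. Baykur, M. Korkmaz, N. Monden, *Sections of surface bundles and Lefschetz fibrations*, Trans. Amer. Math. Soc. 365 (2013).

[BSS] R. İ. Baykur, A. I. Stipsicz, Z. Szabó, *Smooth structures on four-manifolds with finite cyclic fundamental groups*, arXiv:2406.09007.

[D] S. K. Donaldson, *The orientation of Yang–Mills moduli spaces and 4-manifold topology*, J. Differential Geom. 26 (1987).

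[FPS] R. Fintushel, B. D. Park, R. J. Stern, *Reverse engineering small 4-manifolds*, Algebr. Geom. Topol. 7 (2007).

[G] R. E. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[Got] M. J. Gotay, *On coisotropic imbeddings of presymplectic manifolds*, Proc. Amer. Math. Soc. 84 (1982).

[HK] I. Hambleton, M. Kreck, *Cancellation, elliptic surfaces and the topology of certain four-manifolds*, J. Reine Angew. Math. 444 (1993).

[KM] P. B. Kronheimer, T. S. Mrowka, *The genus of embedded surfaces in the projective plane*, Math. Res. Lett. 1 (1994).

[LLP] A. S. Levine, T. Lidman, L. Piccirillo, *New constructions and invariants of closed exotic 4-manifolds*, arXiv:2307.08130.

[LT] R. Ladu, S. Tagliente, *On smooth structures over 4-manifolds with fundamental group of even order*, arXiv:2603.29794.

[MMS] J. W. Morgan, T. S. Mrowka, Z. Szabó, *Product formulas along $T^3$ for Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997).

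[MS] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford University Press, 2017.

[SS] A. I. Stipsicz, Z. Szabó, *Definite four-manifolds with exotic smooth structures*, arXiv:2310.16156.

[Sy] M. Symington, *A new symplectic surgery: the 3-fold sum*, Topology Appl. 88 (1998).

[Ta1] C. H. Taubes, *The Seiberg–Witten invariants and symplectic forms*, Math. Res. Lett. 1 (1994).

[Ta2] C. H. Taubes, *More constraints on symplectic forms from Seiberg–Witten invariants*, Math. Res. Lett. 2 (1995).

[To] R. Torres, *Geography and botany of irreducible non-spin symplectic 4-manifolds with abelian fundamental group*, Glasg. Math. J. 56 (2014).

[ZVC] H. Zieschang, E. Vogt, H.-D. Coldewey, *Surfaces and Planar Discontinuous Groups*, Lecture Notes in Math. 835, Springer, 1980.
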